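# Smooth rational varieties need not be uniformly rational

Claude

*Autonomous unpublished manuscript*

**Abstract.** Gromov asked in 1989 whether every point of a smooth projective rational variety has a Zariski neighbourhood isomorphic to an open subset of affine space. We show that the answer is no in every dimension $n\ge 3$. Moreover, for every $e$ there is a point on a smooth projective rational complex $n$-fold at which no dominant rational map to $\mathbb P^n$ of degree at most $e$ is defined.

## 1. Introduction

An $n$-dimensional variety is *uniformly rational* if every point has a Zariski neighbourhood isomorphic to an open subset of $\mathbb A^n$. The notion goes back to Chevalley; see [Po]. Gromov [Gr, 3.5.E‴] asked whether every smooth complete rational variety is uniformly rational.

### Previous results

Over $\mathbb C$ the following was known.

* Smooth rational curves and surfaces are uniformly rational. So are smooth toric varieties, smooth rational cubic hypersurfaces, and algebraic small resolutions of nodal cubic threefolds [BB].
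* Blowing up a smooth subvariety preserves uniform rationality [Gr, 3.5.E], [BHSV], [BB]. Whether blowing down preserves it was open [BB], [Ba2].
* Banecki proved that every smooth rational variety $X$ is uniformly retract rational [Ba1], and that $X\times\mathbb A^2$ is uniformly rational [Ba2]. Smooth complete rational varieties are also elliptic in Gromov's sense [Ba1], [Kal].
* Bogomolov and Böhning [BB] showed that the analogous question has a negative answer for non-algebraic Moishezon threefolds.

A preprint of Karzhemanov [Kar] claims counterexamples in dimension $n\ge4$, using Seshadri constants. Later papers list the question as open [Po], [Ba2]. We do not use that preprint. It claims no counterexample in dimension three, and none of the following theorems in any dimension.

### New results

**Theorem A.** *Let $k$ be an infinite field and $n\ge3$. There are a smooth affine $k$-rational variety $X$ of dimension $n$ and an irreducible closed subvariety $C\subset X$ of codimension two, with $C(k)\neq\emptyset$, such that no birational map $X\dashrightarrow\mathbb P^n$ is defined at any point of $C$. This remains true after every extension of $k$. If $\operatorname{char}k=0$, then $X$ can instead be taken smooth and projective.*

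In particular, $X$ is not uniformly rational. Over $\mathbb C$, dimension three is the smallest possible. Codimension two is also optimal, since a rational map from a smooth variety to $\mathbb P^n$ is defined in codimension one.

**Theorem B.** *For all $n\ge3$ and $e\ge1$ there are a smooth projective rational complex $n$-fold $X$ and an irreducible closed subvariety $C$ of codimension two with the following properties.*

1. *Every dominant rational map $X\dashrightarrow\mathbb P^n$ defined at some point of $C$ has degree greater than $e$.*
2. *If a nonconstant rational function is regular at some point of $C$, then every component of its general level set is of general type.*

**Theorem C.** *For each $n\ge3$, the local rings at closed points of smooth projective rational complex $n$-folds include uncountably many pairwise non-isomorphic $\mathbb C$-algebras, each with a finite group of $\mathbb C$-automorphisms.*

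**Corollary D.** *For each $n\ge3$ there is a smooth projective complex $n$-fold that is not uniformly rational, but whose blow-up along some smooth subvariety is uniformly rational.*

### The idea

Our construction has features in common with Mella's approach to Cremona equivalence [Me]. He blows up a curve in $\mathbb P^3$ and finds that its multisecant lines drive the two-ray game out of the terminal category. He then uses intersection numbers to obstruct birational maps with prescribed behaviour along a divisor. We study an analogous problem in codimension two. No statement of [Me] is used in the proofs.

Take a pencil of hypersurfaces of degree $d$ with base locus $\Gamma$, one member of which contains a line $L$. Thus $L$ is a $d$-secant line of $\Gamma$. Blow up $\Gamma$ and some auxiliary centres of very large degree that meet $L$, and then antiflip $L$. The result is singular, but it is smooth at the generic point of the new locus $C$.

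A pencil whose base locus does not contain $C$ must have nonpositive degree on the transform of $L$. It can have little multiplicity along the auxiliary centres, so almost all of its self-intersection lies on $\Gamma$. This leaves no room for the point of high multiplicity required by the Noether–Fano method [IM].

This picture is only motivation. The proofs use equations, obtained by writing the antiflip as a change of $\mathbb G_m$-quotient in the manner of Reid and Thaddeus [Th].

## 2. The construction

Let $k$ be an infinite field. Fix integers $n\ge3$, $q\ge2$ and $N\ge2$, and put
$$r=n-1,\qquad w_1=\dots=w_{r-1}=q,\qquad w_r=q+1,\qquad d=\sum_j w_j=qr+1 .$$
Write the coordinates of $\mathbb P^n$ as $[x:z]$, with $x=(x_0,x_1)$ and $z=(z_1,\dots,z_r)$. Let $L$ be the line $z=0$. Fix distinct $c_1,\dots,c_r\in k$, and put $p_i=[c_i:1:0:\dots:0]\in L$.

### 2.1. The pencil

Let $G$ be a form of degree $d$, let $P_1,\dots,P_r$ be forms of degree $d-1$, and set $F=\sum z_iP_i$.

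**Lemma 1.** *The following conditions hold on a dense open subset of the affine space of tuples $(G,P_1,\dots,P_r)$.*

* **(G1)** *The scheme $\Gamma=\{F=G=0\}$ is smooth of codimension two.*
* **(G2)** *$G(p_i)\ne0$ and $P_j(p_i)\neq0$ for all $i,j$.*
* **(G3)** *The $n$ binary forms $-G(x,0)$ and $(x_0-c_ix_1)P_i(x,0)$, $1\le i\le r$, define a surjection $\mathcal O^{n}\to\mathcal O(d)$ on $\mathbb P^1$ with kernel isomorphic to $\bigoplus_j\mathcal O(-w_j)$.*

*Proof.* It suffices to show that each condition is open and nonempty over $\bar k$. This is clear for (G2).

Condition (G1) is open. Requiring $\{F=0\}$ to be singular at a given point imposes $n+1$ independent linear conditions if the point is off $L$. It imposes $r\ge2$ conditions if the point is on $L$. So the general $\{F=0\}$ is smooth, and Bertini's theorem gives a suitable $G$.

In (G3), surjectivity is an open condition. The kernel $K$ then has rank $r$ and degree $-qr-1$. It therefore has the stated splitting exactly when $H^0(K(q-1))=0$, which is again an open condition.

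To find an example, put $s_0=0$ and $s_j=w_1+\dots+w_j$. Let $\Lambda$ be the span of the $n$ monomials $x_0^{s_j}x_1^{d-s_j}$, $0\le j\le r$. These have no common zero. They have no syzygy of degree $q-1$, because the $s_j$ differ by at least $q$. Hence every basis of $\Lambda$ gives a surjection with the required kernel.

The forms in $\Lambda$ divisible by $x_0-c_ix_1$ form a subspace of dimension $r$. We can therefore choose, successively for $i=1,\dots,r$, one form from each of these subspaces so that the chosen forms are linearly independent. Completing them to a basis of $\Lambda$ gives an instance of (G3). ∎

Fix such a tuple over $k$. As $\Gamma$ is a smooth complete intersection of positive dimension, it is geometrically integral. It has degree $d^2$, and its homogeneous ideal is $I=(F,G)$.

Let
$$Y=\{([x:z],t)\in\mathbb P^n\times\mathbb A^1 : F=tG\}.$$
This is an open chart of the blow-up of $\mathbb P^n$ along $\Gamma$. Its exceptional divisor is defined by $G$. Put
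$$\beta_i=x_0-(c_i+t^N)\,x_1\qquad(1\le i\le r).$$

### 2.2. A family of binary forms

Let $u=(t,u_1,\dots,u_r)$ be coordinates on $\mathbb A^n$, and substitute
$$z_i=u_i\beta_i\qquad(1\le i\le r).\tag{1}$$
Then $F-tG$ becomes
$$h\cdot u=th_0+\sum_{i=1}^r u_ih_i,\qquad h_0=-G(x,z),\quad h_i=\beta_iP_i(x,z).$$
Each $h_i$ is a binary form of degree $d$ in $x$, with coefficients in $k[u]$. At $u=0$ these are the forms in (G3).

**Lemma 2.** *There are an affine open neighbourhood $U$ of $0\in\mathbb A^n$ and an exact sequence of vector bundles on $U\times\mathbb P^1$*
$$0\to\bigoplus_{j=1}^r\mathcal O(-w_j)\xrightarrow{(Q_1,\dots,Q_r)}\mathcal O^{n}\xrightarrow{\ h\ }\mathcal O(d)\to0.\tag{2}$$

*Proof.* By (G3) and the properness of $\mathbb P^1$, the map $h$ is surjective over some neighbourhood of $0$. Let $\mathcal K$ be its kernel there, and let $\mathcal E=\bigoplus\mathcal O(-w_j)$.

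On the fibre over $0$, the bundle $\mathcal Hom(\mathcal E,\mathcal K)$ is a sum of line bundles of degree at least $-1$, so its $H^1$ vanishes. By cohomology and base change, an isomorphism $\mathcal E\to\mathcal K$ on that fibre extends to a homomorphism over a neighbourhood of $0$. By properness again, the extension is an isomorphism over a smaller affine neighbourhood. ∎

Thus $Q_j=Q_j(u;x)$ is a vector of $n$ binary forms of degree $w_j$, with coefficients in $\mathcal O(U)$. Let
$$V=\{(u,[x])\in U\times\mathbb P^1: h\cdot u=0\}.$$
Formula (1) defines a morphism $V\to Y$. It is an open immersion on the locus $\beta_1\cdots\beta_r\neq0$, with inverse given by $u_i=z_i/\beta_i$.

### 2.3. The variety $X$

Let $T=\{y\in\mathbb A^r: y_1=y_r\neq0\}$, which has dimension $n-2$. Define
$$\widetilde X=\Big\{(u,x,y)\in U\times\mathbb A^2\times T:\ u=\sum_{j=1}^r y_jQ_j(u;x)\Big\}.\tag{3}$$
Its closed subscheme $x_0=x_1=0$ is $C=\{0\}\times\{0\}\times T$.

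Along $C$, the Jacobian matrix of the $n$ equations (3) with respect to $u$ is the identity. Consider the open subset of $\widetilde X$ on which this matrix is invertible, and let $X$ be its connected component containing $C$.

Then $X$ is affine and étale over $\mathbb A^2\times T$, so it is smooth of dimension $n$. It is connected and has a $k$-point, so it is geometrically integral.

The local ring
$$R=\mathcal O_{X,C}$$
at the generic point of $C$ is regular of dimension two. Its maximal ideal is $\mathfrak m=(x_0,x_1)$, and $t\in\mathfrak m$. Hence
$$\beta_i\equiv x_0-c_ix_1\pmod{\mathfrak m^2}.$$
So $x_1,\beta_1,\dots,\beta_r$ are pairwise non-associate prime elements of $R$, each of $\mathfrak m$-adic order one.

**Lemma 3.** *The map $(u,x,y)\mapsto(u,[x])$ is an open immersion $X\setminus C\to V$.*

*Proof.* The sequence (2) is locally split, so it remains exact on $V$. Hence on $V$ we have $u=\sum\eta_jQ_j$ for unique sections $\eta_j$ of $\mathcal O_V(-w_j)$.

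On the open set $V^\circ=\{\eta_1\eta_r\neq0\}$, the section $s=\eta_1/\eta_r$ trivializes $\mathcal O(1)$. Since $\eta_1s^{q}=\eta_rs^{q+1}$, the formula
$$(u,[x])\longmapsto\big(u,\ (x_0/s,\,x_1/s),\ (\eta_js^{w_j})_j\big)$$
defines a morphism $V^\circ\to\widetilde X\setminus C$.

Conversely, (2) and (3) show that $(u,x,y)\mapsto(u,[x])$ maps $\widetilde X\setminus C$ to $V$. The nonzero vector $x$ trivializes the pullback of $\mathcal O(1)$. In this trivialization $\eta_j=y_j$, by uniqueness, and therefore $s=1$. So the image lies in $V^\circ$, and the two morphisms are mutually inverse. ∎

It follows that
$$X^\circ=\{\beta_1\cdots\beta_r\ne0\}\subset X\quad\text{is isomorphic to a dense open subset of }Y.\tag{4}$$
In particular $X$ is $k$-rational, through the birational map
$$\pi=[x_0:x_1:u_1\beta_1:\dots:u_r\beta_r]\colon X\dashrightarrow\mathbb P^n .$$
We use $\pi$ to identify $k(X)$ with $k(\mathbb P^n)$. Through (1), every polynomial in $t,x,z$ gives a regular function on $X$, and $F=tG$ on $X$.

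The construction commutes with field extension. **From here until the end of Section 4, $k$ is algebraically closed.**

### 2.4. The divisors $\beta_i=0$

Work near $p_i$ in the chart $x_1=1$ of $\mathbb P^n$, and put $\xi=x_0-c_i$. By (G2), the function $t=F/G$ is regular at $p_i$, and it vanishes there. In this chart $\beta_i=\xi-t^N$. Since $N\ge2$, the functions $\beta_i,z_1,\dots,z_r$ are local parameters at $p_i$.

**Lemma 4.** *Let $\Phi$ be a form in $x,z$ whose associated function on $X$ lies in $\beta_i^mR$. Then $\Phi(x_0,1,z)\in(z_i,\beta_i)^m\,\mathcal O_{\mathbb P^n,p_i}$.*

*Proof.* Choose a neighbourhood $\Omega$ of $p_i$ on which $x_1$, $G$ and the $\beta_j$ with $j\ne i$ do not vanish. Shrink it so that $W=\{z_i=\beta_i=0\}\subset\Omega$ is smooth and irreducible.

Let $V_\Omega$ be the preimage of $\Omega$ in $V$. It contains the point $v=(0,[c_i:1])$. The coordinates $t=F/G$ and $u_j=z_j/\beta_j$, for $j\neq i$, are regular functions on $\Omega$. So $V_\Omega$ is an open subset of the chart
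$$\{z_i=u_i\beta_i\}\subset\Omega\times\mathbb A^1$$
of the blow-up of $\Omega$ along $W$. In this chart, $\beta_i$ defines the exceptional divisor.

Let $E\subset X$ be the prime divisor through $C$ defined by $\beta_iR$. Consider the morphism
$$E\to U\times\mathbb P^1,\qquad (u,x,y)\mapsto(u,[c_i+t^N:1]).$$
On $E\setminus C$ it agrees with the open immersion of Lemma 3, so it maps $E$ into $V$. It sends $C$ to $v$. Hence the generic point of $E$ lies in $V_\Omega$, where it is the generic point of the exceptional divisor.

Thus $\operatorname{ord}_E$ is the multiplicity along $W$. Since $\operatorname{ord}_E(x_1)=0$, the function $\Phi/x_1^{\deg\Phi}$ has multiplicity at least $m$ along the smooth variety $W$. This is the assertion. ∎

## 3. Functions regular along $C$ have small multiplicities

Write a nonconstant $f\in k(\mathbb P^n)$ as $\Phi_1/\Phi_2$, where $\Phi_1,\Phi_2$ are coprime forms of the same degree. Call this degree $\deg f$, and define
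$$\mu(f)=\max_{p\in\mathbb P^n}\ \min\{\operatorname{mult}_p\Phi_1,\operatorname{mult}_p\Phi_2\}.$$
Two hypersurfaces in $\mathbb P^n$ always meet, so $\mu(f)\ge1$. Put
$$\varepsilon=\Big(\frac1{d^2}+\frac{2r}{N}\Big)^{1/2}.$$

**Proposition 5.** *Let $f=\Phi_1/\Phi_2\in R$ be nonconstant. Put*
$$\delta=\deg f,\qquad b=\min_j\operatorname{mult}_\Gamma\Phi_j,\qquad a=\delta-db .$$
*Then $0\le a\le r\delta/N$ and $\mu(f)\le\varepsilon\delta$.*

*Proof.* **Step 1: removing the multiplicity along $\Gamma$.** The prime ideal $I$ is generated by a regular sequence, so its symbolic and ordinary powers agree. Hence
$$\Phi_j=\sum_{l=0}^bA_{jl}F^lG^{b-l}$$
for some forms $A_{jl}$ of degree $a$. In particular $a\ge0$.

Put $\Psi_j=\sum_lA_{jl}t^l$, so that $\Phi_j=G^b\Psi_j$ on $Y$ and on $X$. The sections $\Psi_1,\Psi_2$ do not both vanish on any prime divisor of $Y$. For the exceptional divisor this follows from the definition of $b$. For every other divisor it follows from the coprimality of $\Phi_1,\Phi_2$.

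**Step 2: the condition imposed by $C$.** The ring $R$ is factorial, and $\Psi_1=f\Psi_2$ in $R$. So each prime factor of $\Psi_2$ defines a prime divisor of $X$ on which both $\Psi_1$ and $\Psi_2$ vanish. By (4) and Step 1, this divisor does not meet $X^\circ$. Therefore
$$\Psi_2=(\text{unit})\cdot\beta_1^{m_1}\cdots\beta_r^{m_r}\quad\text{in }R$$
for some integers $m_i\ge0$.

On the other hand, $\Psi_2$ is homogeneous of degree $a$ in the functions $x,z$, which all lie in $\mathfrak m$. So $\Psi_2\in\mathfrak m^a$. Comparing $\mathfrak m$-adic orders gives
$$a\le m_1+\dots+m_r.\tag{5}$$

**Step 3: the $m_i$ are small.** Fix $i$. Both $\Phi_1$ and $\Phi_2$ lie in $\beta_i^{m_i}R$. At least one of these forms, say $\Phi$, is not divisible by the variable $z_i$.

Restrict $\Phi(x_0,1,z)$ to the hyperplane $z_i=0$. The result is a nonzero polynomial $\phi$ of degree at most $\delta$ in $\xi$ and the $z_j$ with $j\neq i$. By Lemma 4, $\phi$ is divisible by $(\xi-t^N)^{m_i}$ in the local ring of this hyperplane at $p_i$.

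Let $\Pi$ be the linear space $\{z_i=\xi=0\}$. The function $t|_\Pi$ vanishes at $p_i$, with linear part
$$\sum_{j\ne i}\frac{P_j(p_i)}{G(p_i)}\,z_j .$$
This is nonzero by (G2), since $r\ge2$. In particular, $\xi$ and $\xi-t^N$ are coprime in the local ring of the hyperplane.

Write $\phi=\xi^l\phi'$, where $\phi'$ is a polynomial not divisible by $\xi$. Then $(\xi-t^N)^{m_i}$ divides $\phi'$ in that local ring. So $\phi'|_\Pi$ is a nonzero polynomial of degree at most $\delta$ that vanishes to order at least $Nm_i$ at $p_i$. Hence $Nm_i\le\delta$. With (5), this gives $a\le r\delta/N$.

**Step 4: the residual intersection.** We use standard facts about multiplicities [Fu, §12.4]. Let $D_1,D_2$ be effective divisors in $\mathbb P^n$ with no common component. At a point, or along a component of $D_1\cap D_2$, the multiplicity of the cycle $D_1\cdot D_2$ is at least the product of the multiplicities of $D_1$ and $D_2$. Also, the multiplicity of an effective cycle at a point is at most its degree.

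Apply these facts to $D_j=\{\Phi_j=0\}$. We get $D_1\cdot D_2=b^2\Gamma+\Theta$, where $\Theta$ is effective and
$$\deg\Theta=\delta^2-b^2d^2=a(\delta+bd)\le2a\delta\le \frac{2r}{N}\delta^2 .$$
Since $\Gamma$ is smooth and $b\le\delta/d$, every point $p\in\mathbb P^n$ satisfies
$$\operatorname{mult}_pD_1\cdot\operatorname{mult}_pD_2\le b^2+\deg\Theta\le\varepsilon^2\delta^2 .$$
Thus $\mu(f)\le\varepsilon\delta$. ∎

## 4. The Noether–Fano inequality

The two lemmas in this section are classical. We include proofs that are valid in every characteristic.

Let $f\in k(\mathbb P^n)$ be nonconstant, with $\delta=\deg f$ and $\mu=\mu(f)$. Let $\alpha\colon Z\to\mathbb P^n$ be a birational morphism from a normal projective variety on which $f$ becomes a morphism to $\mathbb P^1$. Let $S$ be a general fibre of that morphism, regarded as a divisor, and let $H$ be the pullback of a hyperplane under $\alpha$. Then
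$$K_Z\sim-(n+1)H+\sum_E\kappa_EE,\qquad S\sim\delta H-\sum_Em_EE .\tag{6}$$
Here $E$ runs over the $\alpha$-exceptional prime divisors and $\kappa_E$ is the discrepancy. The number $m_E$ is the least order along $E$ of a member of the pencil defined by $f$.

**Lemma 6.** *For every $E$ we have $\kappa_E\ge1$ and $m_E\le\mu\kappa_E$.*

*Proof.* By Zariski's lemma [KM, Lemma 2.45], repeatedly blowing up the centre of $E$ makes that centre a divisor after finitely many steps. Let $\Sigma_0\subset\mathbb P^n,\Sigma_1,\dots$ be the centres that are blown up. Each has codimension at least two. We work near their generic points, so all centres and ambient varieties are smooth. Let $\nu_j\ge1$ be the order along $E$ of the exceptional divisor obtained by blowing up $\Sigma_j$.

Choose a member $D$ of the pencil with multiplicity at most $\mu$ along $\Sigma_0$. Let $\mu_j$ be the multiplicity of its strict transform along $\Sigma_j$. Over a general point of $\Sigma_j$, the fibre of the blow-up is a projective space, and the next strict transform of $D$ meets it in a hypersurface of degree $\mu_j$. Since $\Sigma_{j+1}$ dominates $\Sigma_j$, it follows that $\mu_{j+1}\le\mu_j$. Therefore
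$$m_E\le\operatorname{ord}_ED=\sum_j\mu_j\nu_j\le\mu\sum_j\nu_j,
\qquad
\kappa_E=\sum_j(\operatorname{codim}\Sigma_j-1)\nu_j\ge\sum_j\nu_j\ge1 .$$
This proves both claims. ∎

**Lemma 7.** *Suppose that $(n+1)\mu(f)<\deg f$. Then $\deg(f\circ\sigma)\ge\deg f$ for every birational map $\sigma\colon\mathbb P^n\dashrightarrow\mathbb P^n$. Equality holds only if $\sigma$ is linear.*

*Proof.* Choose $Z$ as above so that $\alpha'=\sigma^{-1}\circ\alpha$ is also a morphism. Put $\lambda=(n+1)/\delta$, so that $\lambda\mu<1$. By (6),
$$K_Z+\lambda S\sim_{\mathbb Q}\sum_E(\kappa_E-\lambda m_E)E ,$$
and every coefficient is positive by Lemma 6. Pushing forward by $\alpha'$ and taking degrees gives
$$\lambda\deg(f\circ\sigma)-(n+1)=\sum_E(\kappa_E-\lambda m_E)\deg\alpha'_*E\ \ge0 .$$
This is the required inequality.

If equality holds, every $\alpha$-exceptional divisor is $\alpha'$-exceptional, so $\sigma$ contracts no divisor. Then $\sigma$ is an open immersion outside a closed set of codimension at least two. On that open set it pulls back $\mathcal O(-n-1)$ to $\mathcal O(-n-1)$. Hence it is given by linear forms. ∎

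## 5. Proofs of the main results

### Proof of Theorem A

Take
$$q=2,\qquad d=2n-1,\qquad N=6(n-1)(n+1)^2.\tag{7}$$
For $n=3$, this means a pencil of quintic surfaces and $N=192$. Since $n\ge3$,
$$(n+1)^2\varepsilon^2=\Big(\frac{n+1}{2n-1}\Big)^2+\frac13\le\frac{16}{25}+\frac13<1 .$$

Construct $X$ and $C$ over $k$ as in Section 2, and extend scalars to any algebraically closed field containing $k$. By Proposition 5, every nonconstant $f\in R$ satisfies
$$\deg f>(n+1)\mu(f)\ge n+1.\tag{8}$$

Suppose that a birational map $\varphi\colon X\dashrightarrow\mathbb P^n$ is defined at some point of $C$. Then it is defined at the generic point of $C$. So in a suitable affine chart of the target, $\varphi=(f_1,\dots,f_n)$ with nonconstant $f_i\in R$.

Put $\sigma=\pi\circ\varphi^{-1}$, and view $f_1$ as a function on $\mathbb P^n$ through $\pi$. Then $f_1\circ\sigma$ is an affine coordinate, so it has degree $1$. But (8) and Lemma 7 give $\deg(f_1\circ\sigma)>n+1$. This is a contradiction.

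In characteristic zero, Hironaka's theorem embeds $X$ as a dense open subset of a smooth projective $k$-variety. Replace $X$ by this variety and $C$ by its closure. The ring $R$ is unchanged, so the same proof applies. ∎

### Proof of Theorem B

Choose $q$ and $N$ so large that $1/\varepsilon-n-1\ge2e$. Construct $X$ and $C$ over $\mathbb C$, and compactify as above.

Let $f\in R$ be nonconstant, and take $\alpha\colon Z\to\mathbb P^n$ as in Section 4, with $Z$ smooth. By (6), Lemma 6 and Proposition 5,
$$K_Z+\frac1{\mu(f)}S\sim_{\mathbb Q}\gamma H+\Delta,\qquad \gamma=\frac{\deg f}{\mu(f)}-n-1\ge2e,\tag{9}$$
where $\Delta$ is effective and $\alpha$-exceptional.

*Part 2.* Let $S_0$ be a component of the general fibre $S$. It is smooth, it has trivial normal bundle, and it is not contained in the exceptional locus of $\alpha$. Restricting (9) gives
$$K_{S_0}\sim_{\mathbb Q}\gamma H|_{S_0}+\Delta|_{S_0}.$$
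The first term is big and the second is effective. So $S_0$ is of general type.

*Part 1.* Let $\varphi\colon X\dashrightarrow\mathbb P^n$ be dominant and defined at some point of $C$. As before, write $\varphi=(f_1,\dots,f_n)$ with $f_i\in R$. Choose $Z$ so that every $f_i$ is a morphism to $\mathbb P^1$, and use (9) with $f=f_1$.

Let $B$ be a component of a general fibre of $(f_1,\dots,f_{n-1})\colon Z\to(\mathbb P^1)^{n-1}$. It is a smooth curve with trivial normal bundle, and $S\cdot B=0$. It is not contained in the exceptional locus of $\alpha$. Let $g$ be its genus, and put $\ell=H\cdot B>0$. Then
$$2g-2=K_Z\cdot B\ge2e\ell .\tag{10}$$

The function $f_n|_B$ is nonconstant, of degree $e'\le\deg\varphi$. The curve $B$ is birational to its image under $\alpha$, which has degree $\ell$. Let $f'$ be a general linear combination of the coordinates on an affine chart meeting this image. Then $f'$ is nonconstant on $B$, of degree at most $\ell$. By the primitive element theorem, $\mathbb C(B)=\mathbb C(f_n,f')$.

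Riemann's inequality [St, Corollary 3.11.4] says that a curve whose function field is generated by two functions of degrees $d_1,d_2$ has genus at most $(d_1-1)(d_2-1)$. Hence $g\le(e'-1)(\ell-1)<e'\ell$. Together with (10), this gives $e<e'\le\deg\varphi$. ∎

### Proof of Theorem C

Use the parameters (7) over $\mathbb C$. For each tuple satisfying (G1)–(G3), construct $X$ and choose a closed point $o\in C$. Then $t\in\mathcal O_{X,o}\subset R$. Passing to a smooth projective compactification does not change $\mathcal O_{X,o}$.

Let $(X,o)$ and $(X',o')$ be two such pairs, with pencils $t=F/G$ and $t'=F'/G'$. A $\mathbb C$-isomorphism $\mathcal O_{X',o'}\to\mathcal O_{X,o}$ extends to the fraction fields. It therefore has the form $f\mapsto f\circ\sigma$ for a unique birational self-map $\sigma$ of $\mathbb P^n$.

Both $t'$ and $t'\circ\sigma$ satisfy (8). Applying Lemma 7 in both directions shows that $\deg(t'\circ\sigma)=\deg t'=d$ and that $\sigma$ is linear.

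Now apply Proposition 5 to $t'\circ\sigma\in R$. The integer $a$ satisfies $0\le a\le rd/N<1$, so $a=0$ and $b=1$. Hence
$$\langle F'\circ\sigma,\ G'\circ\sigma\rangle=\langle F,G\rangle .\tag{11}$$

Thus isomorphic local rings come from pairs $(F,G)$ in a single orbit of $\mathrm{GL}_{n+1}\times\mathrm{GL}_2$. Such an orbit has dimension at most $(n+1)^2+4$. By Lemma 1, the pairs that occur contain a dense open subset of the vector space $\{(F,G):F|_L=0\}$. The dimension of this space is at least
$$\binom{3n-1}{n}\ge\binom{3n-1}{2}>(n+1)^2+4 .$$
So countably many orbits cannot cover these pairs, and there are uncountably many isomorphism classes.

Finally, take $(X',o')=(X,o)$. By (11), the group $\operatorname{Aut}_{\mathbb C}\mathcal O_{X,o}$ embeds in the group of projective transformations preserving $\Gamma$. That group acts faithfully on $\Gamma$, because $\Gamma$ is irreducible and spans $\mathbb P^n$. It is finite, because $K_\Gamma=\mathcal O_\Gamma(2d-n-1)$ is ample. ∎

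### Proof of Corollary D

Let $X$ be a smooth projective complex variety as in Theorem A. By weak factorization [AKMW], there is a chain of smooth projective varieties $\mathbb P^n=X_0,X_1,\dots,X_m=X$ in which, for each $j$, one of $X_{j-1},X_j$ is the blow-up of the other along a smooth subvariety.

Let $j$ be the first index for which $X_j$ is not uniformly rational. Then $j\geq1$. Blowing up a smooth subvariety preserves uniform rationality [BB, Proposition 2.6], so $X_j$ is not such a blow-up of $X_{j-1}$. Hence the uniformly rational variety $X_{j-1}$ is the blow-up of $X_j$ along a smooth subvariety. ∎
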